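\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\Cr}{C_r^*}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\supp}{supp}

\title[Prescribed traces for torsion-free groups]
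{Projections of every trace in reduced $C^*$-algebras of torsion-free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For each real number $r\in(0,1)$ we construct a finitely generated
torsion-free group whose reduced $C^*$-algebra contains a projection of
canonical trace $r$. This removes the torsion from a theorem of Yu and
strengthens OpenAI's counterexample to the Kadison--Kaplansky conjecture.
A single finitely presented torsion-free group realizes all computable
values of $r$. We also obtain a countable torsion-free group whose trace
range on $K_0$ is exactly the field of computable real numbers.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a countable group and $\tau_G$ the canonical trace on its
reduced $C^*$-algebra. Write $T(G)$ for the set of traces of projections
in $\Cr(G)$, and $\tau_{G,*}\colon K_0(\Cr(G))\to\R$ for the map given by
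the unnormalized trace on matrices. If $G$ is torsion-free, then
$\tau_{G,*}$ is integer-valued on the image of the reduced Baum--Connes
map \cite[Theorem~0.3]{Luck}. Surjectivity of that map therefore gives
$T(G)=\{0,1\}$, as the Kadison--Kaplansky conjecture predicted.

Three recent results show that other traces occur. OpenAI found a group
with torsion and a projection of irrational trace \cite{OAirr}. Yu proved
that every $r\in(0,1)$ occurs for some finitely generated group, again
with torsion \cite{Yu}. Separately, OpenAI found an infinitely presented
torsion-free group and a projection whose trace lies somewhere in
$(0,1/2)$ \cite{OAKK}. In \cite{Yu} the binary digits of the trace are
measures of open and closed subsets of a compact abelian group. The dual
of a torsion-free abelian group is connected, so that mechanism needs
torsion. We show that the conclusion does not.

\begin{theorem}\label{thm:main}
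For every $r\in(0,1)$ there are a finitely generated torsion-free group
$G_r$ and a projection $e_r\in\Cr(G_r)$ with $\tau_{G_r}(e_r)=r$. The
number of generators and the cohomological dimension of $G_r$ are bounded
independently of $r$.
\end{theorem}

\begin{corollary}\label{cor:main}
\begin{enumerate}[label=\textup{(\roman*)}]
\item No class $[e_r]$ is in the image of the reduced Baum--Connes map.
If $r$ is irrational, neither is any nonzero multiple of $[e_r]$.
\item Every countable subset of $[0,1]$ is contained in $T(G)$ for some
two-generator torsion-free group $G$.
\end{enumerate}
\end{corollary}

Part (ii) is optimal, because $T(G)$ is countable when $\Cr(G)$ is
separable. The construction can also be made effective. This gives
finitely presented examples, and examples whose whole trace range is known.

\begin{theorem}\label{thm:effective}
\begin{enumerate}[label=\textup{(\roman*)}]
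\item The group $G_r$ can be chosen with word problem decidable from an
oracle for $r$. Conversely, for any finitely generated group $G$, every
value of $\tau_{G,*}$ is computable from the word problem of $G$.
\item There is a finitely presented torsion-free group $G$ such that
$T(G)$ contains every computable number in $[0,1]$.
\item Let $\Sigma\subseteq\R$ be nonempty and countable, and suppose that
it contains every real computable from finitely many of its elements. Then
some countable torsion-free group $G$ satisfies
\[
 \tau_{G,*}\bigl(K_0(\Cr(G))\bigr)=\Sigma,\qquad T(G)=\Sigma\cap[0,1].
\]
\end{enumerate}
\end{theorem}

In particular, the Kadison--Kaplansky conjecture and rational surjectivity
of reduced assembly both fail for a finitely presented torsion-free group.
We do not know whether every countable subgroup of $\R$ containing $1$ is
the exact trace range of some group.

The Kadison--Kaplansky conjecture is a theorem for free groups \cite{PV},
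for torsion-free a-T-menable groups \cite{HK}, and for torsion-free
hyperbolic groups \cite{MY,Pus}. Expanders entered the subject through the
counterexamples with coefficients in \cite{HLS}. Irrational, and then
arbitrary, von Neumann dimensions of kernels of group ring matrices were
found in \cite{Aus,Gra,PSZ}. Those results concern groups with torsion and
projections in the von Neumann algebra.

The closest precedent for our proof is \cite{OAKK}, and its general design
is due to that paper. This includes a two-ended tower of expanders whose
long paths are determined by their labels, a random nilpotent cover, and a
model projection built from two factors that degenerate at opposite ends
of an interval. It also includes a weighted estimate that bounds the trace
from above. Selecting a subfamily of relator graphs to obtain a subseries
is the idea of \cite{Yu}.

We add three ingredients: a transfer theorem that preserves the trace
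exactly, an arithmetic construction of infinitely many towers over one
alphabet, and a sequence of model projections with uniform bounds and
explicit traces. No result of \cite{OAirr,OAKK,Yu} is assumed.

\subsection{Organization}
Section~\ref{sec:strategy} outlines the argument.
Sections~\ref{sec:geometry} and~\ref{sec:transfer} prove the transfer
theorem. Section~\ref{sec:towers} constructs the towers, and
Section~\ref{sec:model} the model projections. They are combined in
Section~\ref{sec:gap}. Theorem~\ref{thm:main} and its corollary are proved
in Section~\ref{sec:prescribed}, and Theorem~\ref{thm:effective} in
Section~\ref{sec:effective}.

\section{Strategy of construction}\label{sec:strategy}

A projection in a finite matrix algebra over a torsion-free nilpotent
group has integer trace. An infinite tridiagonal projection can have a
small positive trace. We turn a direct sum of such infinite matrices into
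one finite matrix over a different torsion-free group.

\smallskip
\noindent\emph{Step 1: from a graph to a group.}
Suppose that a fixed matrix $a$ over a free group ring is small in the
regular representation, but is close to a projection $\Pi$ on a
small-cancellation graph $Y$. If the diagonal of $\Pi$ decays quickly, then
$a$ has a spectral gap over the group presented by $Y$. The resulting
projection has the same trace as $\Pi$.

\smallskip
\noindent\emph{Step 2: towers of expanders.}
For each $N$ in an infinite set $\mathcal N$, we build a graph
$\overline Y_N$ with one finite expander for each $k\in\Z$. The constant
function on this expander will represent the $k$th matrix index.

\smallskip
\noindent\emph{Step 3: the model.}
We construct a torsion-free nilpotent group $K_N$ and a tridiagonal
projection $(Q_{kl})_{k,l\in\Z}$ over $\Cr(K_N)$. For a fixed integer $m$,
its trace is
\begin{equation}\label{eq:theta}
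 \theta_N=\frac{(m!)^2}{(2m+1)!}\,\bigl(N(N+1)\bigr)^{-m-1}.
\end{equation}

\smallskip
\noindent\emph{Step 4: the cover.}
A random $K_N$-cover $Y_N$ of $\overline Y_N$ has enough girth for small
cancellation. Averaging its edges over the expanders reproduces $Q_{kl}$.

\smallskip
\noindent\emph{Step 5: the prescribed trace.}
A subfamily $A\subseteq\mathcal N$ gives the trace $\sum_{N\in A}\theta_N$.
These sums fill an interval. Comparison of projections in a free product
then gives all of $(0,1)$.

\subsection{Choosing the constants}\label{sec:constants}
Put $c=10^{18}$ and $m=c(c+1)/2$. They determine the constant $C_0$ of
Proposition~\ref{prop:model}. Next we choose a large prime $q$ and put
$L=\lceil10^8c\log_2q\rceil$. These choices fix the alphabet and the
matrix $a$. Last we choose a large integer $i_0$ and put
\[
 \mathcal N=\bigl\{\lfloor2^{i/(4m+4)}\rfloor:i\ge i_0\bigr\}.
\]
None of these choices depends on $r$.

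A \emph{layer} is a pair $(N,k)\in\mathcal N\times\Z$. Its \emph{height}
and its \emph{scale} are
\[
 h=|k|+\lfloor\log_2N\rfloor,\qquad \Lambda=260h/L.
\]
There are $O(h)$ layers of height $h$, and the least height tends to
infinity with $i_0$. The choice of $L$ ensures that
\begin{equation}\label{eq:L}
 260/L\le10^{-3},\qquad q^{7000\Lambda}\le2^{h/(16c)}.
\end{equation}
An error $o_q(1)$ tends to zero in norm as $q\to\infty$, uniformly in all
later choices. An error $o(1)$ tends to zero as $i_0\to\infty$ with $q$
fixed, uniformly over the layers.

\section{Geometry of the embedded relator graphs}\label{sec:geometry}

This section controls the overlaps between relator graphs in the Cayley
graph. The conclusions parallel \cite[Section~4]{Yu} and \cite{OAKK}. Our
relator graphs are infinite and have automorphisms, and we also need a
neighborhood of each one to embed.

A \emph{labeling} by a finite set $S$ orients each edge and assigns it a
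letter. It is \emph{reduced} if no two edges with the same letter leave,
or enter, the same vertex. A path is \emph{reduced} if it does not
backtrack.

\begin{definition}[Geometric hypotheses]\label{def:geo}
Let $Y=\bigsqcup_jY_j$ be a nonempty countable graph with a reduced
labeling by $S$. Let a group $K_j$ act freely on $Y_j$, preserving labels.
Write $y\mapsto\bar y$ for the map to
$\overline Y=\bigsqcup_jK_j\backslash Y_j$. We require a positive function
$\Lambda$ on the vertices of $\overline Y$, pulled back to $Y$, such that:
\begin{enumerate}[label=(G\arabic*)]
\item $\Lambda$ changes by at most $10^{-3}$ along an edge;
\item if a freely reduced word of length at least $\Lambda(y)$ can be read
from both $y$ and $y'$, then $\bar y=\bar y'$;
\item the ball of radius $100\Lambda(y)$ about $y$ spans a tree.
\end{enumerate}
\end{definition}

Let $\Gamma=\langle S\mid\text{labels of closed paths in }Y\rangle$, and
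let $X$ be its Cayley graph, with one edge for each pair in
$\Gamma\times S$. Attach trees to $Y$ so that each letter leaves and
enters each vertex exactly once, and call the result $\widehat Y$.

Fix an integer $\ell\ge1$ and assume that $\Lambda\ge6\ell$ everywhere.
Let $Z$ be the $2\ell$-neighborhood of $Y$ in $\widehat Y$. It presents
the same group as $Y$. The actions extend to $Z$, with quotient
$\overline Z$. Extend $\Lambda$ to be constant on each attached tree, so
that (G1) and (G3) hold in $Z$.

A \emph{piece} is a path in $Z$, starting at $z$ say, whose label can also
be read from some $z'$ with $\bar z'\ne\bar z$.

\begin{lemma}\label{lem:pieces}
A concatenation of $j\le12$ pieces starting at $z$ reduces to a path of
length at most $2.2j\Lambda(z)$. If it is closed, it is null-homotopic.
\end{lemma}
\begin{proof}
Reducing a piece gives a piece. A reduced path in $Z$ of length greater
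than $4\ell$ lies in $Y$ once $2\ell$ edges are removed from each end.
Since $2\Lambda-4\ell\ge\Lambda+2\ell$, conditions (G1) and (G2) show that
a reduced piece starting at $z$ has length less than $2\Lambda(z)$. On the
ball in (G3) we have $\Lambda\le1.1\Lambda(z)$. The length bound follows by
induction on $j$, and (G3) gives the last assertion.
\end{proof}

Every piece in the sense of \cite{Gru} is a piece in our sense. Thus $Z$
satisfies Gruber's condition $Gr(6)$, and the following facts apply.
\begin{enumerate}[label=(\alph*)]
\item A label-preserving map from a component of $Z$ to $X$ is injective
\cite[Lemma~4.1]{Gru}.
\item Every word that is trivial in $\Gamma$ bounds a van Kampen diagram
whose faces are labeled by simple closed paths of $Z$ and whose interior
arcs are labeled by pieces \cite[Lemma~2.13]{Gru}, \cite[Lemma~2.4]{GS}.
\item (Greendlinger's lemma.) Each disk component of such a diagram has a
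face bounded by one subpath of the boundary of that disk and at most three
interior arcs \cite[Section~V.4]{LS}.
\end{enumerate}

Form the graph with vertices $(v,g)\in\overline Z\times\Gamma$ and an
$s$-edge from $(v,g)$ to $(v',gs)$ for each $s$-edge from $v$ to $v'$. Its
components are called \emph{copies}. By (a), a copy is isomorphic to a
component of $Z$ and embeds in $X$ by its second coordinate. We regard it
as a subgraph of $X$. Its \emph{core} is the part coming from $Y$.

Every edge of $X$ lies in a copy. A path contained in two different copies
is a piece.

\begin{lemma}\label{lem:polygon}
Let $P_1,\ldots,P_n$ be copies and $x_0,\ldots,x_n=x_0$ vertices with
$x_{j-1},x_j\in P_j$. Suppose that each copy meets $P_j$ for at most six
indices $j$. Then there are paths $\gamma_j$ in $P_j$ from $x_{j-1}$ to
$x_j$ whose concatenation is null-homotopic in the graph $X$.
\end{lemma}
\begin{proof}
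Choose the paths and a diagram as in (b) with as few faces as possible.
Suppose that there is a face. Take one given by (c), and a copy $P$
containing its boundary.

This face has no edge on a side $\gamma_j$ with $P_j=P$. Otherwise we could
remove that edge and the face, and reroute $\gamma_j$ around the rest of
the face. The boundary edges of a disk component occur in the same cyclic
order on the boundary of the whole diagram. Hence the exterior subpath in
(c) splits into at most seven subpaths, each lying in some $P_j\ne P$.

The face is therefore bounded by at most ten pieces, contrary to
Lemma~\ref{lem:pieces}. So the diagram is a tree.
\end{proof}

For a copy $P$, choose a shortest chain $P_0,\ldots,P_n=P$ of copies with
$1\in P_0$ and consecutive members meeting. Put $\rho(P)=n$, and choose
$o_P\in P\cap P_{n-1}$, with $o_P=1$ if $n=0$. Let $B_P$ be the ball in
$P$ of radius $10\Lambda(o_P)$ about $o_P$.

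\begin{lemma}\label{lem:overlap}
If $P'\ne P$ and $\rho(P')\le\rho(P)$, then $P\cap P'\subseteq B_P$.
Consequently the sets $P\setminus B_P$ are pairwise disjoint.
\end{lemma}
\begin{proof}
Let $x\in P\cap P'$. The chains for $P$ and $P'$ form a polygon based at
$1$, whose side in $P$ runs from $o_P$ to $x$. Copies that meet have values
of $\rho$ differing by at most one. Thus any copy meets at most three
members of each chain, and Lemma~\ref{lem:polygon} applies.

Lift the resulting closed path to the universal covering tree of $X$. The
reduced path in $P$ from $o_P$ to $x$ is covered by the other sides, and
each of them meets it in a segment. At most three other sides meet $P$, and
their copies differ from $P$. This path is therefore a concatenation of at
most three pieces. Apply Lemma~\ref{lem:pieces}.
\end{proof}

Let $C_P$ be the set of core vertices of $P$ whose distance in $P$ from
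$o_P$ exceeds $20\Lambda(o_P)$. Put $C=\bigcup_PC_P$.

\begin{proposition}\label{prop:forest}
The vertices of $X$ outside $C$ span a forest. Moreover,
$\cd\Gamma\le\max\{2,\sup_j\cd K_j\}$.
\end{proposition}
\begin{proof}
By the presentation of $\Gamma$, the map
$\bigoplus_PH_1(P;\Z)\to H_1(X;\Z)$ is onto. Given a nonzero element
$(\zeta_P)$ of its domain, choose $P$ with $\zeta_P\ne0$ and $\rho(P)$
maximal. The cycle $\zeta_P$ is supported in the core. By (G3), it uses an
edge with an endpoint in $C_P$. By Lemma~\ref{lem:overlap}, no other
$\zeta_{P'}$ uses that edge. Hence the map is injective, and every nonzero
cycle in $X$ meets $C$.

Attaching a cone over each copy now gives an acyclic two-dimensional
$\Gamma$-complex. Only cone points can have nontrivial stabilizers. The
stabilizer of a copy acts on it by deck transformations over
$\overline Z$, so it embeds in some $K_j$. For an action on an acyclic
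complex, $\cd\Gamma\le\sup_\sigma(\cd\Gamma_\sigma+\dim\sigma)$
\cite[Proposition~11]{Serre}. This gives the bound.
\end{proof}

\section{The projection and its trace}\label{sec:transfer}

This section completes Step 1. Let $F$ be the free group on $S$. A matrix
$a=\sum_wa_ww\in M_n(\C[F])$ acts on $\C^n$-valued functions by
\[
 (a\xi)(x)=\sum_wa_w\xi(xw).
\]
We obtain operators $a_F$, $a_{\widehat Y}$ and $a_X$ on the three
corresponding $\ell^2$-spaces. We realize reduced group algebras by right
translations, so that $a_X\in M_n(\Cr(\Gamma))$.

\begin{theorem}\label{thm:transfer}
Let $a$ be self-adjoint and supported on words of length at most $\ell$.
Let $Y$ satisfy Definition~\ref{def:geo}, with $\Lambda\ge6\ell$ and all
degrees at most $\Delta\ge2$. Let $\Pi$ be a direct sum of
$K_j$-equivariant projections on the spaces $\ell^2(Y_j;\C^n)$, extended by
zero to $\widehat Y$. Put $\omega(\bar y)=\Tr\Pi(y,y)$. Suppose that, for
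$\eps=1/100$,
\begin{equation}\label{eq:transfer}
 \norm{a_F}\le\eps,\qquad
 \norm{a_{\widehat Y}-\Pi}\le\eps,\qquad
 \sum_{v\in\overline Y}\omega(v)\Delta^{25\Lambda(v)}\le\eps^2.
\end{equation}
Then $M_n(\Cr(\Gamma))$ contains a projection of trace
$\sum_{v\in\overline Y}\omega(v)$.
\end{theorem}
\begin{proof}
\emph{Step 1: separating the components.}
Let $\Pi^\circ$ be the block-diagonal part of $\Pi$ with respect to the
connected components. Since $a_{\widehat Y}$ is block diagonal,
$\norm{\Pi^\circ-a_{\widehat Y}}\le\eps$. The spectral projection $\Pi'$ of
$\Pi^\circ$ for $[1/2,1]$ therefore satisfies
\[
 \Pi'\le2\Pi^\circ,\qquad
 \norm{\Pi'-a_{\widehat Y}}\le3\eps,\qquad
 \norm{\Pi'-\Pi}\le4\eps.
\]
Projections at distance less than one are equivalent, so $\Pi'$ and $\Pi$
have the same $K_j$-trace on each $Y_j$. Replace $\Pi$ by $\Pi'$. This
preserves $\sum\omega(v)$, and the weighted sum in \eqref{eq:transfer}
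becomes a number $\sigma\le2\eps^2$.

Let $\mathcal Y$ be the disjoint union of the cores of all copies. Its
vertex set is $\overline Y\times\Gamma$. Transport $\Pi$ to each core. This
gives a $\Gamma$-equivariant projection on $\ell^2(\mathcal Y;\C^n)$, still
written $\Pi$, whose $\Gamma$-trace is $\sum\omega(v)$.

\emph{Step 2: approximating $a_X$.}
Let $C_P^+$ be the $\ell$-neighborhood of $C_P$ in $P$. The union $C^+$ of
these sets is the $\ell$-neighborhood of $C$ in $X$.

Paths of length at most $\ell$ starting outside $C^+$ stay in the forest of
Proposition~\ref{prop:forest}. Each component of that forest embeds in the
Cayley tree of $F$. Hence $\norm{(1-\one_{C^+})a_X}\le\eps$, and
\[
 \norm{a_X-\one_{C^+}a_X\one_{C^+}}\le2\eps.
\]

The $2\ell$-neighborhood of $C_P$ lies in $P\setminus B_P$. These
neighborhoods are disjoint by Lemma~\ref{lem:overlap}. Thus
$\one_{C^+}a_X\one_{C^+}$ is the direct sum of the compressions of
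$a_{\widehat Y}$ to the sets $C_P^+$.

Let $J_0\colon\ell^2(\mathcal Y;\C^n)\to\ell^2(\Gamma;\C^n)$ be the partial
isometry that keeps the core vertices in $C_P^+$ and sends them to their
images in $X$. We have shown that
\begin{equation}\label{eq:J0}
 \norm{a_X-J_0\Pi J_0^*}\le5\eps.
\end{equation}

\emph{Step 3: an equivariant replacement for $J_0$.}
Let $N_P$ be the set of core vertices of $P$ outside $C_P^+$, and put
$w=\Delta^{25\Lambda}$. The set $N_P$ lies within $20\Lambda(o_P)$ of
$o_P$, so (G1) gives $|N_P|\le w(y)$ for all $y\in N_P$.

Let $\xi=(\xi_P)$ lie in the range of $\Pi$. Then
$|\xi_P(y)|^2\le\omega(y)\norm{\xi_P}^2$, and so
\[
 \sum_P\sum_{y\in N_P}|\xi_P(y)|^2\le\sigma\norm\xi^2.
\]
The cores through a given $g\in\Gamma$ are indexed by the vertices of
$\overline Y$. Cauchy--Schwarz therefore gives
\[
 \Bigl(\sum_{P:\,g\in N_P}|\xi_P(g)|\Bigr)^2
 \le\sigma\sum_{P:\,g\in N_P}\frac{\norm{\xi_P}^2}{|N_P|}.
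\]
The sum of the right side over $g$ is at most $\sigma\norm\xi^2$.

It follows that $(J\xi)(g)=\sum_{v\in\overline Y}\xi(v,g)$ converges
absolutely. The operator $V=J\Pi$ is bounded and $\Gamma$-equivariant.
Since $\sqrt\sigma\le1.5\eps$, it satisfies
\[
 \norm{V-J_0\Pi}\le1.5\eps,\qquad
 \bigl|\norm{V\xi}-\norm\xi\bigr|\le3\eps\norm\xi
 \quad(\xi=\Pi\xi).
\]

\emph{Step 4: the trace.}
By polar decomposition, the range projection $e'$ of $V$ is equivariantly
equivalent to $\Pi$. Hence it has trace $\sum\omega(v)$. The last estimates
and \eqref{eq:J0} give $\norm{a_X-e'}<15\eps<1/4$.

Thus $1/2$ is not in the spectrum of $a_X$, and the spectral projection $e$
for $(1/2,\infty)$ belongs to $M_n(\Cr(\Gamma))$. Since $\norm{e-e'}<1$,
the projections $e$ and $e'$ are equivalent over the group von Neumann
algebra. Their traces agree.
\end{proof}

\section{Towers of labeled expanders}\label{sec:towers}

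This section constructs the graphs $\overline Y_N$. As in Margulis's
expanders \cite{Mar}, vertices are torsion points of a torus, here over a
function field. A label records an affine map. Two paths with the same
label move apart because the linear parts of these maps play ping-pong.

\subsection{The expanders}
Put $\A=\Fq[t]$. Every $x\in\Fq((t^{-1}))$ is the sum of a polynomial and a
series $\{x\}$ of negative degree. For vectors we take $\{x\}$
coordinatewise. The degree of a vector or matrix is the largest degree of
an entry.

For monic $f\in\A$, let $\mathcal S_f$ be the set of vectors in $\Fq(t)^2$
of negative degree with least common denominator $f$. Multiplication by $f$
identifies $\mathcal S_f$ with the primitive vectors of $(\A/f)^2$, on which
$\SL_2(\A/f)$ acts transitively. Put
\[
 E_-(\alpha)=\begin{pmatrix}1&0\\ \alpha&1\end{pmatrix},\qquad
 E_+(\beta)=\begin{pmatrix}1&\beta t\\0&1\end{pmatrix}.
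\]
An \emph{alternating product} is a product of these matrices with
alternating signs and nonzero arguments in $\A$. For a nonzero vector $z$,
put $\nu(z)=\max\{\deg z_1,\deg z_2+\frac12\}$.

\begin{lemma}\label{lem:pingpong}
\begin{enumerate}[label=\textup{(\roman*)}]
\item For each $z\ne0$ there is a sign with the following property. An
alternating product of $j$ factors, of which the first to act has that
sign, increases $\nu(z)$ by at least $j/2$.
\item The trace of an alternating product
$\prod_{i=1}^jE_-(\alpha_i)E_+(\beta_i)$ has degree
$\sum_i(\deg\alpha_i+\deg\beta_i+1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If the first coordinate realizes $\nu(z)$, then $E_-(\alpha)$ raises $\nu$
by at least $1/2$, and the second coordinate realizes the new value. If the
second realizes it, $E_+(\beta)$ does the same with the roles exchanged.
This proves (i).

For (ii), expand the trace. One term is $\prod_i\alpha_i\beta_it$. Every
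other term omits a factor $\beta_it$ and has smaller degree.
\end{proof}

By (ii), the groups $E_-(\Fq)$ and $E_+(\Fq)$ generate their free product.

Define a $q$-regular bipartite graph $\Theta_f$. Its vertices are
\emph{blocks} $(\alpha,y)$ and \emph{points} $(\beta,x)$, each ranging over
$\Fq\times\mathcal S_f$. The second coordinate is the \emph{position}. For
all $\alpha,\beta,y$, there is an edge from the block $(\alpha,y)$ to the
point
\[
 \bigl(\beta,\{E_-(\alpha)E_+(\beta)y\}\bigr).
\]
Let $B$ be $q^{-1}$ times the incidence operator from blocks to points. The
next proof is the multiplicity argument of Sarnak and Xue \cite{SX}.

\begin{lemma}\label{lem:expander}
Suppose that $f$ has at most two distinct prime factors, each of degree at
least $12$. Then $B$ has norm at most $5q^{-1/12}$ on the orthogonal
complement of the constants.
\end{lemma}
\begin{proof}
For a representation $\sigma$ of $\SL_2(\A/f)$, put
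\[
 B_\sigma=q^{-1}\bigl(\sigma(E_-(\alpha)E_+(\beta))\bigr)_{\beta,\alpha}.
\]
The trivial representation occurs once in $\ell^2(\mathcal S_f)$ and gives
the rank-one operator on constants. It remains to bound $B_\sigma$ for
$\sigma$ irreducible and nontrivial. Let $g\mid f$ be the least modulus
through which $\sigma$ factors, and put $e=\deg g\ge12$.

\emph{Dimension.}
Suppose first that $g=P^i$ is a prime power. The kernel of reduction modulo
$P^{i-1}$ is normally generated by its upper unipotent elements. For $i=1$
this is generation of $\SL_2$ by elementary matrices. For $i>1$ it holds
because $\mathfrak{sl}_2(\A/P)$ is spanned by conjugates of strictly upper
triangular matrices.

Thus the restriction of $\sigma$ to the upper unipotent group $\A/g$
contains a character that is nontrivial on $P^{i-1}\A/g$. Its translates by
squares of units are distinct. They all occur, by conjugation with diagonal
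matrices. Hence $\dim\sigma\ge q^e/4$. Taking tensor products gives
$\dim\sigma\ge q^e/16$ in general.

\emph{Counting.}
Put $j=3e$. Let $\mathcal M$ be the number of tuples in $\Fq^{2j}$ for which
$W=\prod_{u=1}^jE_-(\alpha_u)E_+(\beta_u)$ is congruent to $1$ modulo $g$.

Tuples with a given product $W$ of degree $i$ give distinct walks of length
$2j$ in the $q$-regular Bass--Serre tree. Their endpoints are fixed and at
distance at least $2i$. At most $j-i$ steps move away from the final
vertex, so there are at most $4^jq^{j-i}$ such tuples.

Now count the matrices
$W=1+g\left(\begin{smallmatrix}x&y\\z&w\end{smallmatrix}\right)$ in
$\SL_2(\A)$ of degree $i\le3e$. They satisfy $x+w+g(xw-yz)=0$. If $W\ne1$,
then $i\ge e$, and the number of choices of $(x,w)$ is at most
\[
 q^{i-e+1}\max\{1,q^{i-2e+1}\}\le q^{i+2}.
\]
Each choice determines $yz$. A nonzero value has at most $4^iq$
factorizations. The value zero forces $(1+gx)(1+gw)=1$, hence $x=w=0$.
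Altogether there are at most $2\cdot4^iq^{i+3}$ matrices. Summing over $i$
gives $\mathcal M\le3\cdot16^jq^{j+3}$.

\emph{Conclusion.}
Expand $\Tr(B^*B)^j$ in the regular representation of $\SL_2(\A/g)$. Up to
conjugation, each term is a product as above whose arguments are successive
differences of the matrix indices. Each tuple arises at most $q^2$ times.
Since $\sigma$ occurs $\dim\sigma$ times,
\[
 \frac{q^e}{16}\norm{B_\sigma}^{2j}
 \le q^{3e}q^{2-2j}\mathcal M\le3\cdot16^jq^5.
\]
As $q^{5-e}\le q^{-e/2}=q^{-j/6}$, the bound follows.
\end{proof}

\subsection{The towers and their labels}
Fix a monic irreducible $p$ of degree $12$. For $N\in\mathcal N$, choose
distinct monic irreducibles $p_N$ of degree
$\lfloor(\log_2N)/L\rfloor\ge13$. This is possible for large $i_0$, since
only boundedly many $N$ require any one degree. Give the layer $(N,k)$ the
modulus
\[
 f_k=p_N\,p^{\lfloor h/L\rfloor}
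\]
and a copy of $\Theta_{f_k}$. With $d=\deg f_k$, we have
\begin{equation}\label{eq:sizes}
 \Lambda/22\le d\le\Lambda/20,\qquad \Lambda\ge3000,\qquad
 \tfrac12q^{2d}\le|\mathcal S_{f_k}|\le q^{2d}.
\end{equation}
Call the edges of these graphs \emph{expander edges}. The edge from
$(\alpha,y)$ to $(\beta,x)$ has \emph{direction} $\alpha$ at its point and
direction $\beta$ at its block.

We add \emph{links} from layer $k$ to layer $l$ of the same tower when
$l=k$, and also when $k\ne0$ and $l$ is the neighbor of $k$ closer to zero.
Put $\pi=f_k/f_l\in\{1,p\}$ and $|\pi|=q^{\deg\pi}$. Put $\alpha'=t$ if
$l=k$, and $\alpha'=2t$ otherwise. For a point $(\beta,x)$ in layer $k$, set
\[
 y=\{E_+(1)E_-(-\alpha')x\},\qquad v=\pi y-\{\pi y\},
\]
\[
 \alpha=(4+k-l)t+t^2v_1+t^{14}v_2.
\]
The link goes from $(\beta,x)$ to the point $(\beta,\{E_-(\alpha)\pi y\})$
of layer $l$. Its initial direction is $\alpha'$ and its terminal direction
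is $\alpha$.

Since $p\mid f_l$, the map $y\mapsto(v,\{\pi y\})$ is a bijection from
$\mathcal S_{f_k}$ onto
$\{v\in\A^2:\deg v<\deg\pi\}\times\mathcal S_{f_l}$. Each point of layer
$l$ therefore receives exactly $|\pi|^2$ links from layer $k$, one for each
$v$. At any vertex, the directions of the incident edge ends are distinct
polynomials of degree at most $25$. All vertex degrees are at most
$\Delta=q^{25}$.

Call $x\in\mathcal S_f$ \emph{good} if
\begin{equation}\label{eq:good}
 \deg(x-x')\ge-3\deg g
\end{equation}
for every nonconstant monic $g$ and every $x'\in\mathcal S_g\setminus\{x\}$.
Delete all points whose positions are not good, and call the remaining
tower $\overline Y_N$.

\begin{lemma}\label{lem:good}
At most a proportion $3/q$ of the points in each layer is deleted.
\end{lemma}
\begin{proof}
Put $e=\deg g$. We always have $\deg(x-x')\ge-d-e$, so \eqref{eq:good} can
fail only when $d>2e$. There are at most $q^{3e}$ vectors $x'$ for a given
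$e$. Each has $q^{2(d-2e)}$ vectors $x\in f^{-1}\A^2$ with
$\deg(x-x')<-2e$. Sum over $e\ge1$ and use \eqref{eq:sizes}.
\end{proof}

The \emph{color} of a layer is $(\operatorname{sgn}k,\,h\bmod L)$. A layer
is determined by its color and its modulus. The color of a vertex records
the color of its layer, whether it is a point or a block, and its first
coordinate. For a block $(\alpha,y)$ it also records the coefficient
$\gamma$ of $t^{-1}$ in $y_2$.

Along each edge, the position changes by an affine map $x\mapsto Mx-w$ with
$w\in\A^2$. For an expander edge, $M=E_-(\alpha)E_+(\beta)$ and
$w=\beta\gamma(1,\alpha)$. The colors of its endpoints determine this map,
and we use that pair of colors as its label. In the resulting alphabet,
\begin{equation}\label{eq:letters}
 \begin{gathered}
 q\text{ expander letters leave each block color,}\\
 q^2\text{ expander letters enter each point color.}
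 \end{gathered}
\end{equation}

For a link, $M=\pi E_-(\alpha)E_+(1)E_-(-\alpha')$ and $\deg w<40$. Its
label records the two colors, the data $\alpha',\alpha,\pi,w$, and a phase
$\zeta\in\{\pm1,\pm\mathrm i\}$ to be chosen in Section~\ref{sec:gap}.

Let $S$ be the set of all possible labels subject to these degree bounds.
It is finite and depends only on $q$ and $L$. Labels determine directions,
so the labeling is reduced.

\subsection{Long words and short cycles}

\begin{proposition}\label{prop:base}
For any choice of phases, the graph $\bigsqcup_N\overline Y_N$ has the
following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item A freely reduced word of length at least $\Lambda(v)$ that can be read
from $v$ cannot be read from any other vertex.
\item A nonempty cyclically reduced closed path has length at least
$(\deg f)/26$, where $f$ is the modulus of least degree on the path.
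\end{enumerate}
\end{proposition}
\begin{proof}
(i) Put $\Lambda=\Lambda(v)$. Suppose that a reduced word of length
$\lceil\Lambda\rceil$ is read from $v$ and from $v'\ne v$. At each time, the
two paths are at different vertices of the same color. Their positions $x$
and $x'$ are therefore different.

At each edge end that is incident to a point, put
\[
 z=E_-(-\alpha)\,f\,(x-x').
\]
Here $\alpha$ is the direction of that end, and $f$ is the current modulus
of the first path. Both paths apply the same affine maps, and the change in
$f$ cancels the scalar $\pi$.

Passing through a point thus multiplies $z$ by $E_-$ of a difference of two
distinct directions. Moving to the next point multiplies $z$ by
$E_+(\beta'-\beta)$ through a block, or by $E_+(\pm1)$ along a link. We
obtain at least $\Lambda$ nonzero vectors, related by an alternating
product.

Apply Lemma~\ref{lem:pingpong}(i) to a middle vector. In one of the two
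directions along the path, $\nu(z)$ increases by at least $(\Lambda-2)/4$.

On the other hand, $x'$ is good, so $-2d\le\deg(f(x-x'))<d$ with
$d=\deg f$. Along the first path, $d\le1.01\Lambda/20$. Since directions
have degree at most $25$, the values of $\nu(z)$ lie in an interval of
length $0.152\Lambda+51$. This is a contradiction for $\Lambda\ge3000$.

(ii) At a point of position $x$ in layer $k$, use the vector
$z=E_-(-\alpha)f_kx\in\A^2$. The modulus $f$ divides all moduli on the path.
Modulo $f$, the vector $z$ is primitive and transforms as in (i). Hence
$Wz\equiv z$ for an alternating product $W$ of $2j$ factors, where $j\ge1$
is at most the length of the path. So $f$ divides $\det(W-1)=2-\Tr W$. By
Lemma~\ref{lem:pingpong}(ii), this polynomial has degree between $1$ and
$26j$.
\end{proof}

\section{Projections over nilpotent groups}\label{sec:model}

This section carries out Step 3. The model is the projection associated
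with a cutoff function for a proper action, as in Rieffel's construction
\cite{Rie}. Its trace is the volume of the quotient.

Let $\mathcal R$ be the ring of upper triangular $(c+1)\times(c+1)$ integer
matrices with constant diagonal, and let $U\subseteq\mathcal R$ be the
unitriangular group. Write $\mathcal R_\R$ and $U_\R$ for their real
versions. The group $U^2$ acts by left multiplication on the torus
$\Omega=(\mathcal R_\R/\mathcal R)^2$.

Let $\lambda_1,\lambda_2$ be the two diagonal coordinates, and put
\[
 \Omega_N=\{x\in\Omega:N\lambda_1+(N+1)\lambda_2=0\text{ in }\R/\Z\},
 \qquad K_N=\widehat{\Omega_N}\rtimes U^2.
\]
Since $N$ and $N+1$ are coprime, $\Omega_N$ is connected. Thus $K_N$ is
torsion-free and nilpotent, of Hirsch length $4m+1$. We have
$\Cr(K_N)=C(\Omega_N)\rtimes_rU^2$. Write $u_\kappa$ for the unitary of
$\kappa\in K_N$.

Every $K_N$ is a quotient of the fixed nilpotent group
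$\widehat\Omega\rtimes U^2$. Give it the word metric from a fixed finite
generating set of that group. Balls in $K_N$ then have polynomial growth,
uniformly in $N$.

For a layer $(N,k)$, put
\[
 \hbar_1=2^{-\max\{k,0\}}/N,\qquad \hbar_2=2^{-\max\{-k,0\}}/N.
\]
The smaller of these numbers lies in $(2^{-h-1},2^{-h}]$. Let
$\mathcal B_k$ be the set of $(\gamma_1,\gamma_2)\in U^2$ such that the
entries of $\gamma_i$ above the diagonal lie in $[0,\hbar_i^{-1/(4c)}]$.

\begin{proposition}\label{prop:model}
There is an integer $C_0$, depending only on $c$, with the following
property. For all large $N$ there is a projection $Q=(Q_{kl})_{k,l\in\Z}$
with entries in $\Cr(K_N)$ and $Q_{kl}=0$ for $|k-l|>1$. Writing $h$ for the
height of $(N,k)$, it satisfies:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\tau(Q_{kk})\le2^{-h}$, and $\sum_k\tau(Q_{kk})=\theta_N$;
\item $\norm{Q_{kl}-Q'_{kl}}\le C_0/N$ for some $Q'_{kl}\in\C[K_N]$ with
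Gaussian rational coefficients, $\ell^1$-norm at most $C_0$, and support in
the ball of radius $C_04^h$;
\item $\norm{(u_\gamma-1)Q_{kl}}\le C_0N^{-1/(4c)}$ for all
$\gamma\in\mathcal B_k$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{The cutoff functions.}
Choose real smooth functions $\psi$, $\varphi$ and $\vartheta$ with compact
supports in $U_\R$, $(-1,1)$ and $(1/2,3/2)$ respectively, such that
\[
 \sum_{\gamma\in U}\psi(\gamma g)^2=1,\qquad
 \sum_{k\in\Z}\varphi(s-k)^2=1,\qquad \vartheta(1)=1.
\]
Let $\delta_R$ be the automorphism of $\mathcal R_\R$ that multiplies the
$(i,j)$ entry by $R^{j-i}$, and put $b=\sum_{i<j}(j-i)$. For a positive
integer $R$, the subgroup $\delta_RU$ has index $R^b$ in $U$. Hence
$\psi_R=R^{-b/2}\psi\circ\delta_R^{-1}$ also satisfies
$\sum_\gamma\psi_R(\gamma g)^2=1$. In particular, $\int\psi_R^2=1$ for
Lebesgue measure.

Put $R_i=\lceil\hbar_i^{-1/(2c)}\rceil$. For $\lambda_i>0$ and
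$g_i\in U_\R$, define
\[
 \xi_k(\lambda_1g_1,\lambda_2g_2)
 =\vartheta\bigl(N\lambda_1+(N+1)\lambda_2\bigr)\,
  \varphi\Bigl(\log_2\frac{\lambda_2}{\lambda_1}-k\Bigr)\,
  \psi_{R_1}(g_1)\psi_{R_2}(g_2),
\]
and extend $\xi_k$ by zero to $\mathcal R_\R^2$. On its support,
$\lambda_i/\hbar_i\in[1/16,3]$, and all entries of $\lambda_ig_i$ are
$O(\hbar_i^{1/2})$. For large $N$, the support therefore lies in the open
unit cube centered at zero, which embeds in $\Omega$.

Let $F_{kl,\gamma}\in C(\Omega_N)$ be obtained from
$\xi_k(x)\xi_l(\gamma^{-1}x)$ by periodization and restriction. Put
\[
 Q_{kl}=\sum_{\gamma\in U^2}F_{kl,\gamma}\,u_\gamma.
\]
This sum is finite, and it vanishes for $|k-l|>1$. Also $Q_{kl}^*=Q_{lk}$.

If $x\in\supp\xi_k$ lies over $\Omega_N$, then
$N\lambda_1+(N+1)\lambda_2=1$. At such a point, the coefficient of
$u_\gamma$ in $\sum_jQ_{kj}Q_{jl}$ is
\[
 \sum_{j,\gamma'}\xi_k(x)\,\xi_j(\gamma'^{-1}x)^2\,\xi_l(\gamma^{-1}x)
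 =\xi_k(x)\xi_l(\gamma^{-1}x).
\]
Here we used that all the supports lie in the same cube. Thus $Q^2=Q$. The
bounds below show that $Q$ is bounded, so it is a projection.

\emph{The trace.}
Parametrize the diagonal circle of $\Omega_N$ by
\[
 (\lambda_1,\lambda_2)=\Bigl(\frac sN,\frac{1-s}{N+1}\Bigr),
 \qquad s\bmod N(N+1).
\]
The substitution $x_i=\lambda_ig_i$ in the off-diagonal entries has Jacobian
$\lambda_i^m$. Therefore
\[
 \tau(Q_{kk})=\int_0^1
 \varphi\Bigl(\log_2\frac{\lambda_2}{\lambda_1}-k\Bigr)^2
 (\lambda_1\lambda_2)^m\,\frac{ds}{N(N+1)}.
\]
This is at most $2^{-h}$. Summing over $k$ leaves a beta integral, whose
value is \eqref{eq:theta}.

\emph{The uniform bounds.}
Consider the linear change of variables
\[
 Hx=(\hbar_1^{-1}\delta_{R_1}^{-1}x_1,\ \hbar_2^{-1}\delta_{R_2}^{-1}x_2).
\]
It is diagonal, with entries in $[1,2^{h+1}]$. The parameters of adjacent
layers differ by bounded factors. So the relevant elements
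$\delta_{R_i}^{-1}\gamma_i$ lie in a fixed compact set. There are
$O((R_1R_2)^b)$ such $\gamma$, each of word length $O(2^h)$. For each one,
\[
 \xi_k(x)\xi_l(\gamma^{-1}x)=(R_1R_2)^{-b}\,\Psi(Hx),
\]
where $\Psi$ belongs to a fixed bounded subset of
$C_c^\infty(\mathcal R_\R^2)$.

The periodization of $\Psi\circ H$ has Fourier coefficients
$(\det H)^{-1}\widehat\Psi(H^{-1}z)$, for $z\in\Z^{2m+2}$. Their absolute
sum is a Riemann sum of mesh at most one for a uniformly rapidly decreasing
function. It is $O(1)$, and the terms with $|z|>4^h$ contribute
$O(2^{-h})$. Restriction to $\Omega_N$ does not increase the $\ell^1$-norm.
Truncating and rounding the coefficients proves (ii).

Multiplying $Q_{kl}$ on the left by $u_\gamma$ replaces $\xi_k(x)$ by
$\xi_k(\gamma^{-1}x)$. For $\gamma\in\mathcal B_k$, we have
$\delta_{R_i}^{-1}\gamma_i=1+O(N^{-1/(4c)})$. Each function $\Psi$ thus
changes by $O(N^{-1/(4c)})$ in every $C^j$-norm. The same Fourier estimate
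proves (iii).
\end{proof}

\section{The covers and the uniform spectral gap}\label{sec:gap}

This section joins the two constructions and verifies the hypotheses of
Theorem~\ref{thm:transfer}.

Make the following choices independently. For every edge $e$ starting in
the layer $(N,k)$, choose $\gamma_e$ uniformly in $\mathcal B_k$. For a link
from layer $k$ to layer $l$, also choose its phase $\zeta_e$ and an element
$\kappa_e$ in the ball of radius $C_04^h$, with a joint law such that
\begin{equation}\label{eq:sample}
 2C_0\,\E[\zeta_eu_{\kappa_e}]=Q'_{kl}.
\end{equation}
To obtain such a law, split the coefficients of $Q'_{kl}$ into real and
imaginary parts. Divide the unused probability equally between $u_1$ and
$-u_1$. For expander edges put $\kappa_e=1$.

The \emph{voltage} of $e$ is $\gamma_e\kappa_e$. Let $Y_N$ have vertex set
$\overline Y_N\times K_N$. An edge $e$ from $v$ to $v'$ lifts, with its
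label, to edges from $(v,\kappa)$ to $(v',\kappa\gamma_e\kappa_e)$. The
group $K_N$ acts freely on the left. The graph
$Y=\bigsqcup_{N\in\mathcal N}Y_N$ satisfies (G1) by \eqref{eq:L}, and (G2)
by Proposition~\ref{prop:base}(i).

\subsection{Girth}
Let $\Phi_1$ count the nonempty cyclically reduced closed paths in
$\overline Y$ that have trivial voltage and length at most $250\Lambda(v)$,
where $v$ is the initial vertex.

\begin{lemma}\label{lem:girth}
If $\Phi_1=0$, then \textup{(G3)} holds. Moreover, $\E\Phi_1=o(1)$.
\end{lemma}
\begin{proof}
If (G3) fails at $y$, the ball contains a cycle of length at most
$200\Lambda(y)+1$. On that cycle $\Lambda\ge0.9\Lambda(y)$, so its image in
$\overline Y$ is counted by $\Phi_1$.

Now fix a nonempty cyclically reduced closed path from $v$ of length at most
$250\Lambda$, where $\Lambda=\Lambda(v)$. By
Proposition~\ref{prop:base}(ii) and \eqref{eq:sizes}, the subgraph it
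traverses has girth at least $\Lambda/700$.

Cut the path into at most $10^6$ subpaths of length at most $\Lambda/1500$.
Each is simple, and any two have empty or connected intersection. Adding
them one at a time shows that their union has cycle rank at most $10^{12}$.
Each edge is crossed at most $10^6$ times. Collapsing a spanning tree
therefore leaves a nontrivial reduced word of length at most $c$ in the
remaining edges.

By Magnus's argument, such a word is not a law of $U$. Write it as
$x_{i_1}^{n_1}\cdots x_{i_j}^{n_j}$, with consecutive indices distinct.
Substitute $x_i=1+\sum_{u:\,i_u=i}e_{u,u+1}$. The $(1,j+1)$ entry of the
result is $n_1\cdots n_j\ne0$.

Let $h$ be the height of $v$, and choose $i\in\{1,2\}$ with
$\hbar_i\le2^{-h}$ at $v$. Then $\hbar_i\le2^{-h/2}$ along the whole path.
Condition on the $\kappa_e$, and project the voltage of the path to the
$i$th factor of $U^2$. By the preceding paragraph, some off-diagonal entry
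is a nonzero polynomial in the entries of the $\gamma_e$. Its degree is at
most $c$. Each variable is uniform on at least $2^{h/(8c)}$ values. By the
Schwartz--Zippel lemma, the voltage is trivial with probability at most
$c\,2^{-h/(8c)}$.

At most $2q^{2d+1}\Delta^{250\Lambda+1}\le q^{7000\Lambda}$ such paths
start in a given layer. By \eqref{eq:L}, that layer contributes at most
$c\,2^{-h/(16c)}$ to $\E\Phi_1$. The sum over the layers is $o(1)$.
\end{proof}

\subsection{The operator}
Let $n$ be the number of vertex colors. For a letter $s$ from color $i$ to
color $j$, put $\mathbf s=e_{ij}\otimes s\in M_n(\C[F])$. Define
\[
 T=q^{-2}\sum_{s\ne s'}\mathbf s^*\mathbf s',\qquad
 D=\sum_s c_s\,\mathbf s.
\]
The first sum is over expander letters and the second over link letters.
For links between different layers, $c_s=2C_0\zeta/|\pi|$. For links within
a layer, $c_s$ is half of this value.

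Fix a continuous function $\chi\colon\R\to[0,1]$ that is zero on
$(-\infty,1/3]$ and one on $[2/3,\infty)$. Over the full $C^*$-algebra of
$F$, put
\[
 a'=\chi(T)(D+D^*)\chi(T).
\]
Choose a self-adjoint $a\in M_n(\C[F])$ with $\norm{a-a'}\le10^{-3}$, and
let $\ell\ge1$ bound the lengths of its words. This does not involve $i_0$.
Placing $D$ between two averaging operators is modeled on the zig-zag
product \cite{RVW}.

Embed $\ell^2(Y)$ in $\ell^2(\widehat Y;\C^n)$ by using the color of each
vertex. Let $T_Y$ and $D_Y$ be the operators on $\ell^2(Y)$ obtained by
using only the edges of $Y$. Then $\norm{T_Y}\le1$. The operator $D_Y$ is
tridiagonal in the layers, with blocks of norm at most $2C_0$, so
$\norm{D_Y}\le6C_0$.

\begin{lemma}\label{lem:trees}
For large $q$, we have $a'_F=0$ and
\[
 a'_{\widehat Y}=\chi(T_Y)(D_Y+D_Y^*)\chi(T_Y)+o_q(1).
\]
\end{lemma}
\begin{proof}
The operators $\mathbf s$ define a graph on the pairs
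$(y,\text{color})$ with $y\in\widehat Y$. This graph contains $Y$. Its
cycles, and its reduced paths between vertices of $Y$, lie in $Y$. Indeed,
this holds in $\widehat Y$, and labels determine colors.

Direct each edge outside $Y$ toward $Y$, or toward a chosen root if its
component misses $Y$. At most one such edge points away from any vertex, and
none points away from a vertex of $Y$.

The matrix $q^2(T_{\widehat Y}-T_Y)$ counts reduced expander paths $x,y,x'$
through a block $y$ that are not contained in $Y$. After possibly exchanging
$x$ and $x'$, the edge $xy$ lies outside $Y$ and points toward $y$. By
\eqref{eq:letters}, there are two cases.
\begin{itemize}
\item The edge $yx'$ lies outside $Y$ and points toward $x'$. Each $x$ lies
on at most one such path, and each $x'$ on at most $q^3$.
\item The edge $yx'$ lies in $Y$ or points toward $y$. Each $x$ lies on at
most $q$ such paths, and each $x'$ on at most $q^2$.
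\end{itemize}
Schur's test bounds each of these two matrices by $q^{3/2}$. Including their
transposes gives
\begin{equation}\label{eq:tree}
 \norm{T_{\widehat Y}-T_Y}\le4q^{-1/2}<1/3.
\end{equation}
The same count bounds $T_F$, so $a'_F=0$.

Consider the components of the graph formed by the expander edges alone. By
\eqref{eq:tree}, $\chi(T_{\widehat Y})$ vanishes on those that miss $Y$. A
link whose two ends lie in components meeting $Y$ lies on a reduced path
between vertices of $Y$, so it belongs to $Y$. Hence we have the exact
identity
\[
 a'_{\widehat Y}=\chi(T_{\widehat Y})(D_Y+D_Y^*)\chi(T_{\widehat Y}).
\]
Now use \eqref{eq:tree}, the bound on $D_Y$, and uniform continuity of
functional calculus on bounded sets.
\end{proof}

\subsection{Averaging the links}
We regard $T_Y$ and $D_Y$ as random operators on the fixed space
$\bigoplus_N\ell^2(\overline Y_N)\otimes\ell^2(K_N)$. They are independent.

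Let $\overline T=BB^*-q^{-1}$ be the operator corresponding to $T$ on one
layer, before deletion and without voltages. It has eigenvalue $1-q^{-1}$ on
constants. By Lemma~\ref{lem:expander}, its norm on their complement is at
most $q^{-1/7}$ for large $q$.

\begin{lemma}\label{lem:concentration}
For large $q$ there is a random variable $\Phi_2$ with $\E\Phi_2=o(1)$ and
\[
 \norm{\chi(T_Y)(D_Y-\E D_Y)\chi(T_Y)}\le\Phi_2.
\]
\end{lemma}
\begin{proof}
Condition on $T_Y$. Let $n_k=q|\mathcal S_{f_k}|$ and $d_k=\deg f_k$. The
entries of $T_Y^j$ are operators on $\ell^2(K_N)$, and their norms are
bounded by the entries of $\overline T^{\,j}$. For a point $x$ in layer $k$,
this gives
\[
 \norm{\one_xT_Y^{8d_k}}\le\norm{\overline T^{\,8d_k}\delta_x}
 \le n_k^{-1/2}+q^{-8d_k/7}\le2n_k^{-1/2}.
\]

Let $Z_{kl}$ be the $(k,l)$ block of $D_Y-\E D_Y$, and put
$W=T_Y^{8d_k}Z_{kl}T_Y^{8d_l}$. Then $W$ is a sum of at most $n_k$
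independent centered terms, one for each link. Since $n_k=|\pi|^2n_l$, each
term has norm at most $16C_0/n_k$.

Let $h$ be the height of layer $k$, and expand $(W^*W)^{2h}$. A product in
which some link occurs exactly once has expectation zero. At most
$n_k^{2h}(2h)^{4h}$ products remain. Thus
\begin{equation}\label{eq:moment}
 \E(\Tr\otimes\tau)\bigl((W^*W)^{2h}\bigr)
 \le n_k\bigl(32C_0h\,n_k^{-1/2}\bigr)^{4h}.
\end{equation}

The entries of $(W^*W)^h$ are supported in a ball of $K_N$ of radius
$O(h^24^h)$. This ball has at most $2^{C_1h}$ elements, where the integer
$C_1$ depends only on $c$. Cauchy--Schwarz over the ball gives
\[
 \norm W^{4h}\le2^{C_1h}(\Tr\otimes\tau)\bigl((W^*W)^{2h}\bigr).
\]
Since $\chi(s)\le|3s|^j$ for every $j$ and $d_l\le d_k$, we obtain
\begin{equation}\label{eq:Phi2}
 \norm{\chi(T_Y)Z_{kl}\chi(T_Y)}
 \le3^{16d_k}\Bigl(2^{C_1h}(\Tr\otimes\tau)
   \bigl((W^*W)^{2h}\bigr)\Bigr)^{1/(4h)}.
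\end{equation}

Let $\Phi_2$ be the sum of the right sides over all blocks of all towers.
We have $q^{2d_k}\le n_k\le2^h$, and we may assume $q\ge3^{32}$. By
\eqref{eq:moment}, each summand has expectation $O(hq^{-d_k/2})$. As
$d_k\ge12h/L$, the sum of these expectations is $o(1)$.
\end{proof}

Let $\eta_k$ be the unit vector that is constant and positive on the
remaining points of layer $k$. Define the equivariant projection
\[
 \Pi=\bigoplus_{N\in\mathcal N}\ \sum_{k,l}\eta_k\eta_l^*\otimes Q_{kl}.
\]

\begin{lemma}\label{lem:mean}
We have $\chi(T_Y)\,\E(D_Y+D_Y^*)\,\chi(T_Y)=\Pi+o_q(1)+o(1)$, uniformly in
the voltages.
\end{lemma}
\begin{proof}
All the operators are tridiagonal, so it suffices to treat one block. We
omit the factor $1/2$ on diagonal blocks, since adding the adjoint restores
it. By \eqref{eq:sample} and Proposition~\ref{prop:model}(ii),(iii), the
$(k,l)$ block of $\E D_Y$ is $D^0\otimes Q_{kl}+o(1)$. Here $D^0$ is the
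compression to the remaining points of an isometry that preserves normalized
constants.

Let $T^0$ be the compression of $\overline T$ to the remaining points.
Proposition~\ref{prop:model}(iii) and Schur's test give, on layer $k$,
\[
 T_Y(1\otimes Q_{kl})=(1\otimes Q_{kl})(T^0\otimes1)+o(1).
\]
This relation passes to polynomials, and then to $\chi$. Since
$Q_{kl}^*=Q_{lk}$, the adjoint relation holds on layer $l$. The block in
question is therefore
\[
 \chi(T^0)D^0\chi(T^0)\otimes Q_{kl}+o(1).
\]
By Lemmas~\ref{lem:expander} and~\ref{lem:good}, we have
$\chi(T^0)=\eta_k\eta_k^*+o_q(1)$ on layer $k$, and likewise on layer $l$.
Also $\langle D^0\eta_l,\eta_k\rangle=1+o_q(1)$. The result follows.
\end{proof}

\begin{proposition}\label{prop:family}
Choose $q$ and then $i_0$ sufficiently large. Then
$\Phi=\Phi_1+10^4\Phi_2$ has expectation less than $1/2$. Fix any outcome
with $\Phi<1$. For nonempty $A\subseteq\mathcal N$, let $\Gamma_A$ be the
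group on $S$ presented by $\bigsqcup_{N\in A}Y_N$. Then
$\cd\Gamma_A\le4m+1$, and $M_n(\Cr(\Gamma_A))$ contains a projection of
trace $\sum_{N\in A}\theta_N$.
\end{proposition}
\begin{proof}
The expectation bound follows from Lemmas~\ref{lem:girth}
and~\ref{lem:concentration}. If $\Phi<1$, then $\Phi_1=0$, so (G1)--(G3)
hold. For large $i_0$ we also have $\Lambda\ge6\ell$.

Lemmas~\ref{lem:trees}--\ref{lem:mean} give $\norm{a_F}\le10^{-3}$ and
\[
 \norm{a_{\widehat Y}-\Pi}\le10^{-3}+2\Phi_2+o_q(1)+o(1)\le10^{-2}.
\]
The sum of $\omega$ over a layer is $\tau(Q_{kk})\le2^{-h}$. By
\eqref{eq:L}, $\Delta^{25\Lambda}\le2^{h/2}$. The weighted sum in
\eqref{eq:transfer} is therefore $o(1)$.

All these properties pass to any nonempty subfamily of towers. Apply
Theorem~\ref{thm:transfer} and Proposition~\ref{prop:forest}, using
$\cd K_N=4m+1$.
\end{proof}

\section{Realizing the prescribed trace values}\label{sec:prescribed}

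It remains to pass from a matrix projection to a scalar one. We use the
following case of a result of Dykema and R{\o}rdam
\cite[Proposition~4.2]{DR}. Let $\Gamma$ be a nontrivial group, and let
$x\in K_0(\Cr(\Gamma))$ have trace in $(0,1)$. Then the image of $x$ in
$K_0(\Cr(\Gamma*\Z))$ is the class of a projection in $\Cr(\Gamma*\Z)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
List $\mathcal N$ as $N_1<N_2<\cdots$. By \eqref{eq:theta}, the ratios
$\theta_{N_{j+1}}/\theta_{N_j}$ tend to $2^{-1/2}$. For large $i_0$, they
are all at least $1/2$.

Choose a positive integer $M$ with $r/M\le\theta_{N_1}$. Starting from
$r/M$, subtract $\theta_{N_j}$ at step $j$ whenever the result is
nonnegative. By induction, the remainder after step $j$ is at most
$\theta_{N_j}$. The set $A$ of indices $N_j$ that were used therefore
satisfies
\begin{equation}\label{eq:digits}
 \sum_{N\in A}\theta_N=r/M.
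\end{equation}

Let $e$ be the projection of Proposition~\ref{prop:family}. The class $M[e]$
has trace $r$. In particular, $\Gamma_A$ is nontrivial. Put
$G_r=\Gamma_A*\Z$ and apply the cited result to obtain $e_r$.

The group $G_r$ has $|S|+1$ generators and cohomological dimension at most
$4m+1$. Finite cohomological dimension implies that it is torsion-free.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Part (i) follows from integrality of the trace on the image of assembly
\cite[Theorem~0.3]{Luck}.

For (ii), take the free product of the groups $G_r$ over the required values
$r\in(0,1)$. It is countable and torsion-free, so it embeds in a
two-generator torsion-free group \cite[Theorem~IV.3.1]{LS}. An inclusion of
groups induces a trace-preserving inclusion of reduced $C^*$-algebras.
\end{proof}

\section{Finite presentations and exact trace ranges}\label{sec:effective}

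This section replaces the random choices by computable ones and proves
Theorem~\ref{thm:effective}.

\begin{lemma}\label{lem:computable}
The labeled towers and their voltages can be chosen computably, with
$\Phi\le1/2$.
\end{lemma}
\begin{proof}
Choose the $p_N$ in lexicographic order, and take $\psi,\varphi,\vartheta$
to be computable functions. The base graphs and the elements $Q'_{kl}$ are
then computable. Our random variables take finitely many values, with
computable rational probabilities.

The variable $\Phi$ is a series of nonnegative terms. Each term is a
computable function of finitely many variables; see \eqref{eq:Phi2}. The
proofs of Lemmas~\ref{lem:girth} and~\ref{lem:concentration} give computable
bounds on the expectations of the tails. Hence the expectation of $\Phi$,
conditioned on any finite assignment of positive probability, is a
computable real.

Assign the variables one at a time, keeping this conditional expectation
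below $1/2$. A suitable value always exists, and the strict inequality can
be verified in finite time. In the resulting outcome, every partial sum of
$\Phi$ is at most $1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:effective}]
(i) Use the choices of Lemma~\ref{lem:computable}. The numbers $\theta_N$
are rational, so the set $A$ in \eqref{eq:digits} is computable from $r$.

Let $w$ be a nonempty cyclically reduced word that is trivial in $\Gamma_A$.
Apply Greendlinger's lemma \cite[Section~V.4]{LS} to a diagram as in
Section~\ref{sec:geometry}(b). Some cyclic permutation of $w$ contains a
subword $u$ such that $uv$ labels a simple closed path in $Y$, and $v$
consists of at most three pieces.

If $v$ starts at $y$, then $|v|\le7\Lambda(y)$ by Lemma~\ref{lem:pieces},
while $|uv|>100\Lambda(y)$ by (G3). Thus replacing $u$ by $v^{-1}$ shortens
$w$. Also $\Lambda(y)<|w|$ and $|uv|<2|w|$. The labels of closed paths
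satisfying these two bounds form a finite set that can be listed from $A$.
Dehn's algorithm therefore solves the word problem of $\Gamma_A$, and hence
of $G_r$, from an oracle for $r$.

The converse is an approximation argument of the kind used for
$L^2$-invariants in \cite{LU}. Let $e$ be a projection in a matrix algebra
over $\Cr(G)$. Choose a self-adjoint group ring matrix $a_0$ with Gaussian
rational coefficients and $\norm{a_0-e}<1/10$. Put
$a_{j+1}=3a_j^2-2a_j^3$. By functional calculus, $a_j$ is within $2^{-j}$ of
a fixed projection equivalent to $e$. The traces of the $a_j$ are computable
from the word problem, so the trace of $e$ is too.

(ii) If $r$ is computable, then $G_r$ is recursively presented by (i). There
is a finitely presented torsion-free group containing every recursively
presented torsion-free group \cite[Theorem~3.9]{Chi}. This group has the
required property.

(iii) The hypothesis makes $\Sigma$ a subfield of $\R$. Let $G$ be the free
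product of the groups $G_r$ of (i), over $r\in\Sigma\cap(0,1)$. Then
$T(G)\supseteq\Sigma\cap[0,1]$, and the trace range contains $\Sigma$.

Every class in $K_0(\Cr(G))$ comes from a finite subproduct, by continuity
of $K$-theory. The word problem of that subproduct is decidable from
finitely many elements of $\Sigma$. By (i), the trace of the class belongs
to $\Sigma$.
\end{proof}

\section*{Acknowledgement}
The design of the torsion-free construction is due to OpenAI \cite{OAKK}.
The overlap estimates and the subseries method originate in \cite{OAirr}
and \cite{Yu}.

\end{document}
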